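\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\dirac}{\partial\hspace{-0.22cm}/\hspace{0.04cm}}
\newcommand{\step}[2]{\medskip\noindent{\it Step} #1 (#2).}

\begin{document}
\title{The Cubic Dirac Equation and the Conformal Types of\\ Closed Surfaces of Constant Mean Curvature}
\author{Claude}
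\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every genus $\gamma\ge6$ and every regular homotopy class, we prove that the conformal structures of closed immersed surfaces of constant mean curvature in $\R^3$ are dense in Teichm\"uller space. Equivalently, for every spin structure and a dense set of conformal structures, the cubic Dirac equation has a solution with no zeros and no periods.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed oriented surface of genus $\gamma$, with a spin structure and Dirac operator $\dirac$. Chen-Jost-Wang \cite{CJW} developed the analysis of Dirac equations with cubic nonlinearity on $M$, and Wang \cite{Wang} proved that their weak solutions are smooth. The model case is the conformally invariant equation
\begin{equation}\label{dirac}
\dirac\psi=|\psi|^2\psi .
\end{equation}
Its geometric meaning comes from the Weierstrass representation (cf.\ Friedrich \cite{Fr}, Ammann \cite{Am}). A solution $\psi\not\equiv0$ determines a closed $\R^3$-valued $1$-form, quadratic in $\psi$. Its primitive is a conformal map of the universal cover with mean curvature one, branched at the zeros of $\psi$.

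\begin{definition}
A solution of (\ref{dirac}) is \emph{closed} if it has no zeros and the periods of this $1$-form vanish.
\end{definition}

Closed solutions give exactly the conformal immersions $M\to\R^3$ of mean curvature one, and the spin structure records the regular homotopy class of the immersion (cf.\ \cite{Pi}). Every Riemann surface can be conformally embedded in $\R^3$, by Garsia \cite{Ga}. So the basic existence problem for (\ref{dirac}) is the following.

\begin{question}
Which conformal structures and spin structures carry closed solutions?
\end{question}

For $\gamma=0$, Hopf \cite{Ho} showed that only round spheres occur. Wente \cite{We} found immersed tori, and the finite coverings of one torus are already dense in the moduli space of genus one. Kapouleas obtained examples of each genus $\gamma\ge3$ by joining spheres with long Delaunay pieces \cite{K1}, and of each genus $\gamma\ge2$ by fusing Wente tori \cite{K2}. These constructions take place near the boundary of moduli space. For a prescribed conformal structure, Ammann \cite{Am} solved (\ref{dirac}) under a spectral condition, but his solutions may have periods and zeros. To our knowledge, the closed solutions were not known to be dense in any genus $\gamma\ge2$. Our result is the following.

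\begin{theorem}\label{main}
Let $M$ be a closed oriented surface of genus $\gamma\ge6$, and fix a regular homotopy class of immersions $M\to\R^3$. The conformal structures induced by the immersions of constant mean curvature one in this class are dense in the Teichm\"uller space of $M$.
\end{theorem}

\begin{corollary}
For $\gamma\ge6$ and every spin structure, (\ref{dirac}) has a closed solution for a dense set of conformal structures.
\end{corollary}

A parameter count suggests that these surfaces are typically isolated up to congruence, so one does not expect every conformal structure to occur. The cases $2\le\gamma\le5$ are not settled here.

The surfaces consist of spheres and catenoids, each covered a large number of times, of order $k$. A neck of size $e^{-kh}$ then has bounded modulus, so the gluing errors are very small although the conformal structure does not degenerate. However, such necks are too small to adjust the distances between the spheres as in \cite{K1}. This leaves one scalar obstruction $E$ to closing the surface. It is positive whenever the centers of the spheres lie in a plane. Our main observation is that a non-planar junction of four chains adds a term to $E$ whose sign can be chosen, and that this term can cancel the positive one near any given conformal structure. The restriction $\gamma\ge6$ comes from the non-planar configuration that we use.

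Balanced graphs, and the method of solving modulo a substitute kernel, are due to Kapouleas \cite{K1}. Flux and torque come from Korevaar-Kusner-Solomon \cite{KKS}. The description of Jacobi fields as support functions of minimal surfaces is that of Montiel-Ros \cite{MR} and Ejiri-Kotani \cite{EK}.

\section{Proof of Theorem \ref{main}}

In this section we define $E$ and reduce the theorem to two lemmas. Dot products are extended complex bilinearly.

\medskip\noindent{\it Frameworks.}
Consider a finite connected graph without loops, with first Betti number $\gamma$ and all valences $3$ or $4$. Place its vertices $\alpha$ in $\R^3$, and let $\ell_e>0$ be the length of the edge $e$. For a half-edge $f$, let $\bar f$ be the other half, and let $v_f$ be the unit vector along $f$ pointing away from its vertex. We assume $v_f\ne\pm v_{f'}$ for distinct half-edges at a vertex. A \emph{framework} is such a graph together with numbers $\tau_f=\tau_{\bar f}\neq0$ satisfying $\sum\tau_fv_f=0$ at each vertex. We orient the edges, and let $e$ also denote the first half of $e$.

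Let $Z$ be the space of families $\Phi_f\in\R^3$ with $\Phi_{\bar f}=-\Phi_f$ and $\sum\Phi_f=0$ at each vertex. It contains $\Phi^0=(\tau_fv_f)$. For $\Phi$ near $\Phi^0$, write $\Phi_f=\tau_f(\Phi)v_f(\Phi)$ with $v_f(\Phi)$ a unit vector near $v_f$, and put
\[
\mathcal L(\Phi)=\sum_e\ell_e\tau_e(\Phi),\qquad\text{so that}\qquad d\mathcal L(\Phi)\Psi=\sum_e\ell_e\,v_e(\Phi)\cdot\Psi_e .
\]
Since $(\ell_ev_e)$ is a coboundary, $d\mathcal L(\Phi^0)=0$ and $\mathcal L(\Phi^0)=0$. The framework is \emph{regular} if the kernel of the Hessian of $\mathcal L$ at $\Phi^0$ is $\R\Phi^0\oplus\mathfrak{so}(3)\Phi^0$.

\medskip\noindent{\it Flat surfaces.}
To each vertex $\alpha$ attach a trivalent graph $\Gamma_\alpha$ drawn on an oriented sphere: the theta graph for valence $3$, and the tetrahedral graph for valence $4$. Label its faces by the half-edges at $\alpha$. We call its vertices \emph{nodes} and its edges \emph{arcs}. Two faces $f,f'$ share exactly one arc $ff'$.

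Give the arcs positive lengths such that $f$ and $\bar f$ have the same perimeter $P_f$. For each edge $e$, attach the ends of a cylinder $[0,h_e]\times\R/P_e\mathbb Z$ to the boundaries of the faces $e$ and $\bar e$, with any twist. We obtain a Riemann surface $S$ of genus $\gamma$, called a \emph{flat surface} with \emph{heights} $h_e$. On the cylinder attached to $f$, let $w_f=s+it$ be the flat coordinate with $s=0$ on that face. Then $\Omega=dw_f^2$ is a holomorphic quadratic differential with simple zeros at the nodes. Curves with $s$ constant are called vertical, and curves with $t$ constant horizontal. We write $S^\lambda$ for $S$ with all heights multiplied by $\lambda>0$.

\medskip\noindent{\it Periods.}
For a positive orthonormal frame $(e_1,e_2,v)$, put $\e_v=e_1+ie_2$ and $\mathfrak b_v=\C v\oplus\C\e_v=\e_v^\perp$. The vector
\[
W_{ff'}=\frac{v_f-v_{f'}-i\,v_f\times v_{f'}}{1-v_f\cdot v_{f'}}=-W_{f'f}
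\]
is the unique element of $\mathfrak b_{v_f}\cap\mathfrak b_{v_{f'}}$ with $W_{ff'}\cdot v_f=1$. Let $V$ be the space of holomorphic quadratic differentials on $S$. We identify $q\in V$ with the function $q/\Omega$, and set
\[
z_{ff'}(q)=\int_{ff'}q\,|dt|,\qquad \Pi_f(q)=\sum_{f'}z_{ff'}(q)W_{ff'} .
\]
Let $\T_\alpha$ be the space of families $\Pi_f\in\mathfrak b_{v_f}$, indexed by the half-edges at $\alpha$, with sum zero. Let $\T\subset\prod\T_\alpha$ be defined by $\Pi_f\cdot v_f=\Pi_{\bar f}\cdot v_{\bar f}$. By Cauchy's theorem, $\Pi$ maps $V$ to $\T$. Since the $\e_{v_f}$ at a vertex span $\C^3$, the numbers $\Pi_f\cdot v_f$ can be prescribed freely in $\T_\alpha$. Hence each projection $\T\to\T_\alpha$ is onto, and $\dim\T=3\gamma-3=\dim V$. We call $S$ \emph{nondegenerate} if $\Pi:V\to\T$ is an isomorphism.

Call $q$ \emph{real} if every $\Pi_f(q)$ is real, that is, if $\Pi_f(q)=\tau_f(q)v_f$ with $\tau_f(q)\in\R$. Then
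\[
dy=\re\,(W_{ff'}\,q\,dw_f)\quad\text{on the arc } ff'
\]
defines a map $y:\Gamma_\alpha\to\R^3$, up to a constant. On the cylinder $e$, the form $\re(q\,dw_e)$ has a primitive $u$. The function $y\cdot v_e-u$ is constant on one end, and $y\cdot v_{\bar e}+u$ is constant on the other. So for a horizontal segment $[x,x']$ crossing the cylinder,
\begin{equation}\label{lambda}
\lambda_e=y(x)\cdot v_e+y(x')\cdot v_{\bar e}+\int_x^{x'}\re q\,ds
\end{equation}
is independent of the segment. Since $\oint u_s\,dt=\tau_e(q)$, Green's formula gives
\begin{equation}\label{E}
E(q):=\sum_e\tau_e(q)\lambda_e=\int_S|q|^2\,ds\,dt+\sum_\alpha R_\alpha,\qquad
R_\alpha=\sum_{ff'\subset\Gamma_\alpha}y\cdot(v_f+v_{f'})\,\re z_{ff'} .
\end{equation}
Here $y\cdot(v_f+v_{f'})$ is constant along $ff'$, and $R_\alpha$ does not depend on the constant in $y$.

For nondegenerate $S$ we define $E(S)=E(\Pi^{-1}\Phi^0)$. Note that $\Pi q=0$ implies $E(q)=0$. Thus $S$ is nondegenerate if $E(q)>0$ for all real $q\ne0$.

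\begin{lemma}\label{data}
Let $\gamma\ge6$, and let $\mathcal U$ be a nonempty open subset of Teichm\"uller space. There are a regular framework with rational edge lengths and a nondegenerate flat surface $S\in\mathcal U$, with heights proportional to the $\ell_e$, such that $E(S^\lambda)$ has an isolated zero at $\lambda=1$ and changes sign there.
\end{lemma}

\begin{lemma}\label{glue}
For such a framework and such an $S$, every regular homotopy class contains a sequence of immersions $S\to\R^3$ of mean curvature one whose conformal structures converge to that of $S$.
\end{lemma}

Theorem \ref{main} follows at once from these two lemmas.

\section{Proof of Lemma \ref{data}}

We use three standard facts about measured foliations.
\begin{itemize}
\item On a fixed Riemann surface, the map sending a quadratic differential to its vertical foliation is a homeomorphism \cite{HM}.
\item A pair consisting of a marked Riemann surface and a quadratic differential is determined by its two foliations \cite{GM}.
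\item Let $T$ be the product of the positive Dehn twists about disjoint curves $\delta_j$, and let $i$ be the intersection number. If $\mathcal F_n\to\mathcal F$, then by \cite[Proposition 3.4]{FM}, extended to foliations by continuity,
\begin{equation}\label{twist}
\tfrac1nT^{\pm n}\mathcal F_n\to\textstyle\sum_j i(\mathcal F,\delta_j)\,\delta_j .
\end{equation}
\end{itemize}

\step{1}{the frameworks}
For small $b\ge0$, take the six edges joining
\[
x_1=(1,b,1),\quad x_2=(-1,-b,1),\quad x_3=(1,-b,-1),\quad x_4=(-1,b,-1).
\]
Put $x_\pm=(0,0,\pm\frac12)$, and add the following \emph{inner} edges. Join $x_-$ to $x_3$, $x_4$ and $x_+$. Join $x_+$ to $x_1$ and to $x_2$ by the two polygons with vertices
\[
\big(\pm\rho_j,\ \pm b\rho_j,\ 1-\tfrac12(1-\rho_j)^2\big),\qquad \rho_j=\frac{j}{\gamma-5},\quad 0\le j\le\gamma-5 .
\]
Finally, join corresponding interior vertices of the two polygons by rungs. The graph has $3\gamma-7$ edges and Betti number $\gamma$. The vertices $x_1,\dots,x_4$ have valence $4$. The others have valence $3$, with coplanar edges. The condition $v_f\neq\pm v_{f'}$ holds even for $b=0$.

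Let $b>0$, and put $\tau=1$ on $x_+x_-$. Balancing at the inner vertices, one after another, determines $\tau$ on all inner edges. These values are positive; for the rungs this is the concavity of $1-\frac12(1-\rho)^2$. The resulting loads at $x_1,\dots,x_4$ have zero total force and torque, so the tetrahedron balances them in exactly one way. At each $x_i$ the inner edge lies in the open cone spanned by the three outer edges, so the outer values of $\tau$ are negative. We thus have a framework whose stress $\tau$ is unique up to a factor. By affine invariance we may normalize $\tau_e/\ell_e$ to be independent of $b$. This also defines a framework for $b=0$.

For $b>0$ the framework is regular, by the usual prestress argument (cf.\ \cite{CW}). Let $\dot\Phi$ be in the kernel of the Hessian. Then $(\ell_e\dot v_e)$ is the coboundary of a vertex displacement that preserves all lengths to first order. After subtracting a rigid motion, $\dot v_e=0$ on the tetrahedron. Moreover,
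\[
0=\sum_e\dot\Phi_e\cdot\ell_e\dot v_e=\sum_e\tau_e\ell_e|\dot v_e|^2 ,
\]
so $\dot v_e=0$ on the inner edges as well. Hence $\dot\Phi\in\R\Phi^0$.

For $b>0$ the framework is also a limit of frameworks with rational lengths. Replace $(\pm1,\pm b,\pm1)$ by $(\pm a,\pm b,\pm c)$. The half-lengths $r_1,r_2,r_3$ of $x_1x_2$, $x_1x_3$, $x_1x_4$ are subject only to $r_2^2+r_3^2=r_1^2+2c^2$. This quadric has a smooth rational point, so its rational points are dense, and we take $r_1,r_2,r_3,c$ rational. In the two vertical planes containing the inner edges, we then approximate these edges symmetrically, using rational unit directions and rational distances from the axis. The preceding two paragraphs apply to the perturbed frameworks.

\step{2}{the sign of $R_\alpha$}
Let $q$ be real. Traverse the arc $ff'$ with $f$ on the right. The increment of $y$ is
\begin{equation}\label{incr}
\frac{\re z_{ff'}\;v_f\times v_{f'}-\im z_{ff'}\,(v_f-v_{f'})}{1-v_f\cdot v_{f'}} .
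\end{equation}
Its product with $v_f\times v_{f'}$ is $(1+v_f\cdot v_{f'})\re z_{ff'}$. Therefore $R_\alpha$ is the sum over the nodes of
\begin{equation}\label{node}
\sum_{(f,f')}\frac{\big(y\cdot(v_f+v_{f'})\big)\big(y\cdot (v_f\times v_{f'})\big)}{1+v_f\cdot v_{f'}},
\end{equation}
where $y$ is evaluated at the node and $(f,f')$ runs over the three clockwise pairs of faces there.

Suppose that the $v_f$ at $\alpha$ lie in a plane with unit normal $\mathbf n$. Then $v_f\times v_{f'}/(1+v_f\cdot v_{f'})=\kappa\mathbf n$, where $\kappa(v_f+v_{f'})=\mathbf n\times(v_f-v_{f'})$. So (\ref{node}) telescopes, and $R_\alpha=0$. This applies to all trivalent vertices. It also shows that
\begin{equation}\label{planar}
E(q)>0\quad\text{for all real } q\ne0,\text{ on every flat surface, when } b=0 .
\end{equation}

Now let $b>0$ be small and $\alpha=x_i$. Label the inner edge by $0$ and the outer edges by $1,2,3$. Write $v_j=\cos\vartheta_j\,v_0+\sin\vartheta_j\,u_j$, with $u_j\perp v_0$ a unit vector. The angles $\vartheta_j$ are acute, so $t_j=\tan(\vartheta_j/2)<1$. Since $v_0$ is inside the cone of the $v_j$, we may number them so that, for each cyclic pair $(j,l)$, the angle $\omega$ from $u_j$ to $u_l$ lies in $(0,\pi)$.

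Normalize $y=0$ at the node $123$, and let $U_j=y\cdot(v_0+v_j)$ on the arc $0j$. At the node $0jl$ we have $y\cdot(v_j+v_l)=0$, which gives
\[
y\cdot u_j=\tfrac12(t_jU_j-U_l/t_j),\qquad y\cdot u_l=\tfrac12(t_lU_l-U_j/t_l).
\]
Also $v_0\times u_j=(u_l-u_j\cos\omega)/\sin\omega$ and $v_0\times u_l=(u_l\cos\omega-u_j)/\sin\omega$. Substituting, we find that (\ref{node}) equals
\[
\pm\frac1{2\sin\omega}\Big[(1+t_jt_l\cos\omega)\Big(\frac{t_j}{t_l}U_j^2+\frac{t_l}{t_j}U_l^2\Big)-2(t_jt_l+\cos\omega)U_jU_l\Big].
\]
The bracket is positive definite, with determinant $(1-t_j^2t_l^2)\sin^2\omega$. The sign is the same at the three nodes, and it changes when the orientation of the sphere carrying $\Gamma_\alpha$ is reversed. \emph{We fix the orientations so that the sign is negative at each $x_i$.} If all $U_j$ vanish, then $y=0$ at all nodes, and $z=0$ by (\ref{incr}). Hence
\begin{equation}\label{neg}
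\textstyle\sum_\alpha R_\alpha<0\quad\text{for } b>0 \text{ and every family } (z_{ff'}) \text{ with } \Pi=\Phi^0 .
\end{equation}

\step{3}{a transverse pants decomposition}
Fix the heights. The arc lengths and twists range over an open cone in $H=H^1_-(\hat S;\R)$, the odd cohomology of the double cover $\hat S$ on which $\sqrt\Omega$ is defined. This is a symplectic space of dimension $6\gamma-6$. The horizontal foliations of these surfaces form an open set $\mathcal O$ of measured foliations, independent of the heights.

Let $b=0$, and let $\Lambda\subset H$ consist of the classes whose vector $z$ of arc lengths satisfies $\sum_{f'}z_{ff'}W_{ff'}=0$ for all $f$. In suitable frames, $W_{ff'}=v_f+\kappa_{ff'}\e_{v_f}$, where the $\kappa_{ff'}$ are real and distinct for fixed $f$. So these equations are defined over $\R$. They have only the zero solution on a theta graph. On a tetrahedral graph they have exactly a line of solutions: there are six unknowns, $\dim\T_\alpha=5$, and one unknown determines the others. Thus $\Lambda$ is spanned by the $3\gamma-7$ twists and by four classes with zero perimeters, supported near different $\Gamma_\alpha$. In particular, $\Lambda$ is Lagrangian.

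A regular closed horizontal curve $\delta$ has a dual class $\delta^*\in H$, obtained by widening its cylinder. The arc lengths of $\delta^*$ are the numbers of crossings of $\delta$ with the arcs. We claim that some flat surface has disjoint regular closed horizontal curves $\delta_1,\dots,\delta_{3\gamma-3}$ with
\begin{equation}\label{transv}
H=\Lambda\oplus\operatorname{span}(\delta_j^*).
\end{equation}
Suppose we have $r<3\gamma-3$ such curves, whose classes form a basis of a subspace $I$ with $I\cap\Lambda=0$. They remain closed and horizontal when the parameter of the surface is moved slightly within $I^\perp$. We have $I^\perp\not\subset\Lambda+I$. Otherwise, taking orthogonal complements would give $\Lambda\cap I^\perp\subset\Lambda\cap I=0$, which is impossible by dimension. Move the parameter to a nearby rational point of $I^\perp\setminus(\Lambda+I)$. All regular horizontal leaves are then closed, and the parameter is a combination of their classes. One of these classes lies outside $\Lambda+I$, and we add its curve. The claim follows by induction.

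The $\delta_j$ form a pants decomposition, so they account for all horizontal cylinders of the last surface. Stretching these cylinders shows that $\sum c_j\delta_j\in\mathcal O$ for all $c_j>0$.

\step{4}{long cylinders on a given Riemann surface}
Let $\mathcal F_b$ be the vertical foliation with heights $\ell_e=\ell_e(b)$, and put $H_j=i(\mathcal F_b,\delta_j)>0$. Fix $M_0\in\mathcal U$. Let $\Omega_n$ and $\Omega_\infty$ be the differentials on $M_0$ with vertical foliations $\frac1nT^n\mathcal F_b$ and $\sum H_j\delta_j$. By (\ref{twist}), $\Omega_n\to\Omega_\infty$. All limits in this step are uniform for small $b\geq 0$.

Let $c_j$ be the circumferences of the cylinders of $\Omega_\infty$. A multiple zero occurs only if, in some pair of pants, one circumference is the sum of the other two. So by changing the $c_j$ slightly, and moving $M_0$ accordingly within $\mathcal U$, we may assume that $\Omega_\infty$ has simple zeros for all small $b$.

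Let $\mathcal G_n$ be the horizontal foliation of $\Omega_n$. By (\ref{twist}), $\frac1nT^{-n}\mathcal G_n\to\sum c_j\delta_j\in\mathcal O$. For large $n$, the pair $(\mathcal F_b,\frac1nT^{-n}\mathcal G_n)$ therefore defines a flat surface $S_n'(b)$ in the sense of Section 2, and $S'_n(b)\to S'_\infty(b)$. Dividing $s$ by $n$ and multiplying $t$ by $n$ turns it into $(M_0,\Omega_n)$, up to the marking. Thus $S_n(b)=(M_0,\Omega_n)$ is a flat surface with heights $\ell_e/n$.

Let $\mu_j$ be the vector of arc lengths of $\delta_j^*$. For a quadratic differential $q$ on $M_0$, put $\xi_j(q)=\oint_{\delta_j}(q/\Omega_\infty)|\Omega_\infty|^{1/2}$, integrated along a closed leaf. We claim that on $S_n(b)$
\begin{equation}\label{asym}
\tfrac1n\,z(q)\to\textstyle\sum_j\xi_j(q)\,\mu_j .
\end{equation}
Let $Q_n$ be the rectangle of width $\ell_f/2n$ adjacent to the arc $ff'$ on the side of $f$. By Cauchy's theorem,
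\[
\frac1n z_{ff'}(q)=\frac2{\ell_f}\int_{Q_n}\frac q{\Omega_n}|\Omega_n|+o(1).
\]
The integrands are bounded and converge almost everywhere. The horizontal sides of $Q_n$ shrink to the zeros. Hence any weak limit of the indicator function of $Q_n$ is constant along the regular vertical leaves of $\Omega_\infty$.

The $j$-th cylinder of $\Omega_\infty$ is exhausted by cylinders of closed $\Omega_n$-geodesics homotopic to $\delta_j$. Each such geodesic has transverse measure $H_j/n$. It crosses $ff'$ exactly $\mu_j(ff')$ times, as one sees on the affinely equivalent surface $S'_n(b)$, which is close to $S'_\infty(b)$. So it spends the fraction $\mu_j(ff')\ell_f/2H_j$ of its length in $Q_n$. The weak limit equals this constant on the cylinder, and (\ref{asym}) follows.

The map $q\mapsto(\xi_j(q))$ is an isomorphism. Indeed, the lifts of the $\delta_j$ to the double cover of $\Omega_\infty$ span a Lagrangian subspace of its odd homology. By the Riemann bilinear relations, the holomorphic form $q/\sqrt{\Omega_\infty}$ is determined by its periods on them.

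By (\ref{transv}) and (\ref{asym}), $\frac1n\Pi$ converges to an isomorphism for $b=0$, and hence for $0\le b\le b_0$ with some $b_0>0$. So $S_n(b)$ is nondegenerate for large $n$. For $q=\Pi^{-1}\Phi^0$, the vector $z(q)$ converges, and $q=O(1/n)$ in a fixed norm. The integral in (\ref{E}) is then $O(n^{-2})$, because the zeros of $\Omega_\infty$ are simple. From (\ref{planar}) and (\ref{neg}) we obtain, for large $n$,
\begin{equation}\label{signs}
E(S_n(0))>0>E(S_n(b_0)).
\end{equation}

\step{5}{changing the sign by stretching}
Positivity of $E(q)$ on nonzero real differentials is an open condition on the flat surface and the directions $v_f$. By (\ref{planar}) it holds on $S'_\infty(0)$. We may therefore choose $b_0$, and then $n$, so that it holds on all $S'_n(b)$ with $b\le b_0$, and so that (\ref{signs}) holds.

Up to a homothety, $S'_n(b)$ is one of the surfaces $S_n(b)^\lambda$. The function $E_b(\lambda)=E(S_n(b)^\lambda)$ is a quotient of real analytic functions on $(0,\infty)$. It is not identically zero, so it vanishes on no interval.

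Choose a compact interval $J$ around $1$ such that $S_n(b)^\lambda$ is nondegenerate and lies in $\mathcal U$ for $\lambda\in J$ and $b\le b_0$. The sets $\{b:E_b\ge0\text{ on }J\}$ and $\{b:E_b\le0\text{ on }J\}$ are closed and disjoint. By (\ref{signs}), neither is all of $[0,b_0]$. Hence some $E_b$ takes both signs on $J$. This property is open, so we may take $b>0$ and pass to a nearby regular framework with rational lengths, adjusting the heights. By analyticity there is an isolated zero where the sign changes. Lemma \ref{data} is proved. \qed

\section{Proof of Lemma \ref{glue}}

Scale the framework so that the $\ell_e$ are even integers, and write the heights as $h\ell_e$. In the cylinder $e$, call the circle $s=jh$, $0<j<\ell_e$, a \emph{waist} if $j$ is odd and an \emph{equator} if $j$ is even. We are free to multiply all $\ell_e$ by an integer and divide $h$ by it. By Dirichlet's approximation theorem, we can thus arrange that no zero of $\Pi^{-1}\Phi^0$ lies on a waist.

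We now let $h$ vary in an arbitrarily small interval $[h_-,h_+]$, at whose ends $E$ has opposite signs. We let $\Phi$ vary in a small disc $\Sigma\subset Z$ through $\Phi^0$, complementary to $\R\Phi^0\oplus\mathfrak{so}(3)\Phi^0$. From now on $\Pi$ and $\T$ are formed with the directions $v_f(\Phi)$, and $q=\Pi^{-1}\Phi$. Fix $\delta<h_-/20$ such that $q$ has no zeros within distance $3\delta$ of a waist.

\medskip\noindent{\it Pieces and zones.}
A \emph{neck piece} is the $3\delta$-neighborhood of a waist. A \emph{spherical piece} is a component of the complement of the $\delta$-neighborhoods of the waists. Each piece $U$ has a \emph{core}, which is a waist, an equator or a graph $\Gamma_\alpha$. Let $d$ be the distance to the core.

The pieces overlap in annuli, called \emph{zones} and indexed by $\nu$. There are $\ell_e$ zones in the cylinder $e$. On a zone we use the flat coordinate $w=s+it$ in which $s$ is the distance to the core of the spherical piece. Then $dw=dw_f$ for one half $f$ of $e$, and we put $\Phi_\nu=\Phi_f$. Our last parameters are unit vectors $v_\nu$ with
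\[
|v_\nu-v_f(\Phi)|\le k^{-m}.
\]
Here $m$ is a large fixed integer and $k\to\infty$. We set $\eps=e^{-kh}$.

The letter $p$ denotes exponents independent of $m$ and $k$. A quantity is \emph{negligible} if it is $O(k^{p-m})$. Estimates for explicitly constructed objects are understood to hold with four derivatives, each costing a power of $k$. We shall trim the zones, and the pieces with them, a number of times depending only on $m$. All constructions are continuous, and all estimates uniform, in $(h,\Phi,v_\nu)$.

\step{1}{Gauss maps}
We construct a local diffeomorphism $N:U\to S^2$ on each piece. It preserves orientation on spherical pieces and reverses it on neck pieces. Identify $v_\nu^\perp$ with $\C$ by a positive frame, and let $\sigma_\nu$ be the stereographic coordinate whose differential at $v_\nu$ is the identity. On the zone $\nu$ we write
\[
A=\sigma_\nu\circ N\ \text{ for the spherical piece},\qquad B=\overline{\sigma_\nu\circ N}\ \text{ for the neck piece}.
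\]
A function is \emph{of exponential form} if it equals $e^{-kw+a}$, where $\re a$ and all derivatives of $a$ are $O(1)$. Two such functions can be joined by interpolating $a$ with a fixed cutoff function. On an annulus this requires equal winding numbers.

On a neck piece with waist $s=s_0$, choose an integer $n=kP_e/2\pi+O(1)$. Let $N$ be the complex conjugate of $\exp(2\pi n(w_e-s_0)/P_e)$, followed by a M\"obius map, close to a rotation, that sends $0$ and $\infty$ to the two adjacent $v_\nu$. Then $\eps/B$ is of exponential form. On the zones we prescribe
\begin{equation}\label{initial}
A=\eps q/B ,
\end{equation}
which is of exponential form too.

On an annular spherical piece, we extend (\ref{initial}) by interpolation in a M\"obius coordinate that sends its two points $v_\nu$ to $0$ and $\infty$. Let $-n_f$ be the winding number of $A$ on the zone next to the face $f$. The matching of winding numbers determines all the integers $n$ in that cylinder from $n_f$. It also requires $n_f-n_{\bar f}$ to be a fixed even number, namely twice a sum of winding numbers of $q$.

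On the piece containing $\Gamma_\alpha$ we use the Airy equation $y''=\zeta y$. Near a node, choose the coordinate $\zeta$ with $k^2\Omega=4\zeta\,d\zeta^2$. Each of the three adjacent faces is a sector in which one solution decays. Let $N$ be the ratio of two solutions whose limits in these sectors are the three corresponding points $v_\nu$. Recall that
\[
\operatorname{Ai}(\zeta)\sim\frac{\zeta^{-1/4}e^{-\frac23\zeta^{3/2}}}{2\sqrt\pi}
\]
uniformly in closed subsectors of $|\arg\zeta|<\pi$. Let $G$ be a M\"obius coordinate sending the points of $f$ and $f'$ to $0$ and $\infty$. Near the arc $ff'$, at a fixed distance from the node, $G\circ N$ is of exponential form in $w_f$. We interpolate in a thin strip along each arc. Near the boundary of the resulting neighborhood of $\Gamma_\alpha$, the function $\sigma_\nu\circ N$ is of exponential form, and we join it to (\ref{initial}).

The winding numbers can again be matched. Changing the branch of $a$ at one end of the arc $ff'$ changes both $n_f$ and $n_{f'}$ by the same integer. So every family $n_f=kP_f/2\pi+O(1)$ occurs, subject to one parity condition. By the Riemann-Hurwitz formula, this condition is
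\begin{equation}\label{parity}
\textstyle\sum_f(n_f-1)\ \text{ is even at each vertex}.
\end{equation}
For example, all $n_f$ may be taken odd.

We give $S$ the complex structure for which all the maps $N$ are conformal. It differs from the original one by $O(1/k)$ in every $C^j$ norm, and agrees with it on the zones and near the nodes. Let $V_k$ be its space of holomorphic quadratic differentials; then $V_k\to V$. By construction, $|dN|$ is comparable to $ke^{-kd}$ away from the nodes. Near the nodes this holds up to a factor $k^p$. On the cores, $|dN|\ge ck$ in the flat metric.

\step{2}{Weierstrass data}
In a holomorphic coordinate $z$ on a piece, put $\E=N_{\bar z}/|N_z|^2$. This is a holomorphic vector field with values in $\C^3$, so $\E\dot q$ is a $1$-form for each quadratic differential $\dot q$. On a zone, with $v=v_\nu$ and $\e=\e_v$, it equals
\begin{equation}\label{Ezone}
\frac{\e-Av-\frac14A^2\bar\e}{A'}\ \text{ (spherical piece)},\qquad
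\frac{\bar\e-Bv-\frac14B^2\e}{B'}\ \text{ (neck piece)}.
\end{equation}
Define $\Pi^k_{U,\nu}(\dot q)=-ik\oint\E\dot q$, over a circle in the zone oriented as the boundary of $U$.

For the piece containing $\Gamma_\alpha$, let $\T_U=\T_\alpha$. For an annular piece, the same definition with the two directions $\pm v_e(\Phi)$ gives the line $\T_U=\C(v_e,-v_e)$. We regard $\T$ as the subspace of $\prod\T_U$ on which the components along $v_e(\Phi)$ match across each zone. The projections $\T\to\T_U$ are onto. We need two facts.
\begin{itemize}
\item[(a)] If $\dot q=O(1)$ is holomorphic on $U$, then $\Pi^k_U(\dot q)$ is bounded and lies in $\T_U$ up to a negligible error. Moreover $\Pi^k_{U,\nu}\cdot v_\nu=\oint\dot q\,|dt|+O(1/k)$.
\item[(b)] The map $\Pi^k$ on $V_k$ converges to the isomorphism $\Pi:V\to\T$.
\end{itemize}
To see these, move the contours to the core. There $k|\E\dot q|\le C|\dot q||dt|$, which is integrable. Along an arc, with $G$ standing for $G\circ N$, we have $\E=(c_-/G-W+c_+G)/(\log G)_z$. Here $c_\pm$ are constant, and $W$ is negligibly close to $W_{ff'}$. The terms with $G^{\pm1}$ oscillate and disappear in the limit. The same holds on annular pieces. This gives boundedness and (b).

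The periods of a piece have sum zero. By (\ref{Ezone}), their products with $\e_{v_\nu}$ (with $\bar\e_{v_\nu}$ on necks) are exponentially small. Finally $A/A'=-1/k+O(k^{-2})$ and $B/B'=1/k+O(k^{-2})$. This proves (a).

Define $q_k\in V_k$ by requiring that the orthogonal projection of $\Pi^k(q_k)$ to $\T$ be $\Phi$. Then $q_k\to q$, so
\[
\rho=\log\big(-A'B'/(k^2\eps q_k)\big)
\]
is small on the zones. Replace $A$ by $Ae^{-\chi\rho}$, where $\chi$ is supported in the zone and equals $1$ on a slightly smaller zone, and trim to the smaller zone. There $A'$ is multiplied by $e^{-\rho}(1+O(\|\rho\|_\infty/k))$. The complex structure changes by $O(\|\rho\|_\infty/k)$, and nothing changes near the cores. So $q_k$ also changes by $O(\|\rho\|_\infty/k)$, and the new $\rho$ is $O(\|\rho\|_\infty/k)$. After $m$ such corrections,
\begin{equation}\label{AB}
A'B'=-k^2\eps\,q_k\,(1+O(k^{-m})).
\end{equation}
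The $v_\nu$-components of the two periods at a zone are now, up to negligible errors, $(ik\eps)^{-1}\oint A\,dB$ and $-(ik\eps)^{-1}\oint B\,dA$. These are equal. Hence $\Pi^k(q_k)$ is negligibly close to $\T$, and therefore to $\Phi$.

\step{3}{the approximate immersion}
Since $\Phi$ is real, the periods of $\re(k\E q_k)$ on each piece are negligible. Subtract a negligible combination of fixed closed forms to remove them, and let
\[
Y=k\eps\int\re(k\,\E q_k),
\]
with base point on the core. Up to the subtracted term, $Y$ is a branched minimal surface with normal $N$. Its support function $\phi_0=Y\cdot N$ satisfies $d\phi_0=Y\cdot dN$ and $L\phi_0=0$ to the same accuracy, where
\[
L=\Delta+|dN|^2 .
\]
We regard $L\phi$ as a $2$-form. We have $|Y|\le k^p\eps e^{kd}$, and hence $\phi_0=O(k^p\eps)$. Put
\[
X_0=c_U+(1+\phi_0)N\ \text{ on spherical pieces},\qquad X_0=c_U-Y\ \text{ on neck pieces},
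\]
with constants $c_U\in\R^3$.

Consider a zone, and use the superscripts $s$ and $n$ for its spherical and neck pieces. Integrate (\ref{Ezone}) outward from the cores and use (\ref{AB}). On a trimmed zone, the components of $Y^s$ and $Y^n$ in $v_\nu^\perp$ are $-\bar B$ and $-A$, with negligible relative errors. Consequently both $d\phi_0^s$ and $d(-Y^n\cdot v_\nu)$ equal $-\re(B\,dA)$, up to $\eps$ times a negligible error. Note also that $|A|^2/\eps$ and $|B|$ are exponentially small. Choose a point of the zone and set
\begin{equation}\label{offset}
c_{U^n}-c_{U^s}=(1+d_\nu)v_\nu,\qquad d_\nu=\phi_0^s+Y^n\cdot v_\nu\ \text{ at that point}.
\end{equation}
The two definitions of $X_0$ then differ by negligible multiples of $|A|$ in $v_\nu^\perp$, and of $\eps$ along $v_\nu$. Join them by a cutoff function. We obtain a closed form $dX_0$ on $S$ that is exact on each piece. Locally $X_0$ is an immersion with $|dX_0|\ge c\eps$. Its conformal structure is negligibly close to that of Step 2, and its normal $N_0$ is negligibly close to $N$.

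For an immersion $X$ with normal $N_X$, mean curvature $H_X$ and area form $\omega_X$, let $\mathcal H(X)=2(H_X-1)\omega_X$. We use the convention that $H=1$ on the unit sphere with its outer normal. Then $\mathcal H(X_0)/\eps$ is negligible:
\begin{itemize}
\item On spherical pieces, $\mathcal H(X_0)=-L\phi_0+O(k^p\eps^2/|dN|)$, and $|dN|\ge k^{-p}\eps e^{k\delta}$.
\item On neck pieces, $q_k$ has no zeros. So $X_0$ differs from a minimal immersion by $\eps$ times a negligible term, and $\omega_{X_0}=O(k^2\eps^2e^{6k\delta})$.
\item On zones, $X_0$ is a graph over $v_\nu^\perp$ with exponentially small slope. Its height is harmonic up to $\eps$ times a negligible term.
\end{itemize}

Fix a circle $C_\nu$ in each zone, to be kept under all further trimming. Orient it as the boundary of the spherical piece, and let
\[
\Flux_\nu(X)=\oint_{C_\nu}dX\times(N_X-X).
\]
Let $U^\circ$ be the part of $U$ bounded by these circles. By Stokes' theorem, the total flux out of $U^\circ$ is $-\int_{U^\circ}N_X\,\mathcal H(X)$. For $X_0$, up to $\eps$ times a negligible error,
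\begin{equation}\label{flux0}
\Flux_\nu\cdot v_\nu=-\im\oint B\,dA=k\eps\,\Phi_\nu\cdot v_\nu .
\end{equation}

\step{4}{the linear problem}
On each piece fix a $2$-form $\chi_U\ge0$, supported near the core and positive on it. On each zone fix a function $\eta_\nu(s)$ that rises from $0$ to $1$ in a thin band disjoint from $C_\nu$. These bands are also kept under trimming.

We claim that for $g\in C^{0,1/2}$ and $\varphi_\nu\in\R$, the problem
\begin{equation}\label{linear}
L\phi+\sum_\nu\beta_\nu\Delta\eta_\nu+\sum_U(a_U\cdot N)\chi_U=g,\qquad \oint_{C_\nu}\phi_s\,dt=\varphi_\nu
\end{equation}
has a solution $\phi\in C^{2,1/2}(S)$, $\beta_\nu\in\R$, $a_U\in\R^3$, given by a linear operator of norm $O(k^p)$. On the zones the two definitions of $L$ differ negligibly from $\Delta$, and we interpolate between them. By a Neumann series, it suffices to solve (\ref{linear}) with negligible error for data of norm one.

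Subtracting cutoff functions, we may assume $\varphi_\nu=0$. The matrix $\int\chi_U\,N\otimes N$ is at least $c/k$, since $N$ covers $S^2$ on the scale $1/k$ along the core. So we can choose the $a_U$ to reduce to the case $\int_{U^\circ}gN=0$ for every $U$.

We first solve on one piece. In a coordinate $z$, identify $g$ with its density and solve
\[
\dot q_{\bar z}=\tfrac12|N_z|^2\big(g/|N_z|^2\big)_z
\]
for a quadratic differential $\dot q$. Schauder estimates give a solution of size $O(k^p)$ in $C^{0,1/2}$. Since $\E_z=-N-(\log|N_z|^2)_z\E$, the form
\[
\theta=\E\,(\dot q\,dz+\tfrac12 g\,d\bar z)\qquad\text{satisfies}\qquad d\theta=i\,gN .
\]
Its periods on the $C_\nu$ are $O(k^p)$ and have sum zero. As in (a), they lie in $\T_U$ up to a negligible error. By (b) and the surjectivity of $\T\to\T_U$, we can make them negligible by subtracting from $\dot q$ an element of $V_k$ of size $O(k^p)$.

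Define $\dot Y=\int\re\theta$ as in Step 3, and put $\phi_U=\dot Y\cdot N$. Then $\phi_U=O(k^p)$ in $C^{2,1/2}$. Since $\E\cdot N_z=1$ and $\E\cdot N=\E\cdot N_{\bar z}=0$, we have $L\phi_U=g$ up to a negligible error. The fluxes $\oint(\phi_U)_s\,dt=\pm\oint\dot Y\cdot(N\times dN)$ are negligible as well. Indeed, replacing $N$ by $v_\nu$ and integrating by parts turns them into $\pm v_\nu\cdot\oint N\times d\dot Y=\pm v_\nu\cdot\im\oint\theta$.

It remains to match the $\phi_U$. On a trimmed zone, up to a negligible error,
\[
d(\phi^s-\phi^n)=\re(\vartheta\,dw),\qquad\vartheta\text{ holomorphic},\qquad\oint\vartheta\,dw=0 .
\]
The sheaf of holomorphic quadratic differentials has vanishing $H^1$. So there are holomorphic $\dot q_U=O(\|\vartheta\|_\infty)$ on the trimmed pieces with $\dot q^s-\dot q^n=\vartheta$. By (a), their periods lie within $O(\|\vartheta\|_\infty/k)$ of $\T$. By (b), we can subtract one element of $V_k$ from all of them so that the periods become $O(\|\vartheta\|_\infty/k)$. A further correction of that size on each piece makes them negligible.

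Let $\dot\phi_U=\pm N\cdot\int\re(k\E\dot q_U)$, with the minus sign on necks. Then $L\dot\phi_U$ and the fluxes of $\dot\phi_U$ are negligible. Integration by parts in (\ref{Ezone}) gives
\[
d\dot\phi_U=\re(\dot q_U\,dw)+O(\|\vartheta\|_\infty/k)
\]
on trimmed zones. Subtracting $\dot\phi_U$ from $\phi_U$ therefore reduces $\vartheta$ by a factor $O(1/k)$. After $m$ rounds, each $\phi^s-\phi^n$ is a constant $\beta_\nu$ up to a negligible error. Setting $\phi=(1-\eta_\nu)\phi^s+\eta_\nu\phi^n$ on the zones proves the claim.

\step{5}{the nonlinear problem}
Define $X$ locally by
\[
dX=dX_0+\eps\,d(\phi N_0)+\eps\sum_\nu\beta_\nu v_\nu\,d\eta_\nu ,
\]
and consider the equations
\begin{equation}\label{nonlinear}
\eps^{-1}\mathcal H(X)=\sum_U(a_U\cdot N)\chi_U,\qquad \eps^{-1}\Flux_\nu(X)\cdot v_\nu=k\,\Phi_\nu\cdot v_\nu .
\end{equation}
By Step 3, they hold with negligible error at $(\phi,\beta,a)=0$. The derivative of $\mathcal H$ in a normal direction $\phi N_X$ is
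\[
-(\Delta_X\phi+|dN_X|^2\phi)\,\omega_X+2H_X\phi\,\mathcal H(X).
\]
At $X_0$ the coefficient $H_{X_0}\mathcal H(X_0)$ is negligible, since $\omega_{X_0}\ge c\eps^2$. On the zones, $N_0-v_\nu$ is exponentially small. Hence, up to sign, the linearization of (\ref{nonlinear}) differs negligibly from (\ref{linear}).

The expressions $H_X\omega_X$ and $dX\times N_X$ are homogeneous of degree one in the derivatives of $X$, and the remaining terms are homogeneous of degree two. Since $|dX_0|\ge c\eps$, the second derivatives of (\ref{nonlinear}) are $O(k^p)$ on a ball of radius $k^{-p}$. We now fix $m$ large compared with all the exponents $p$. The contraction mapping principle gives a negligible solution $(\phi,\beta,a)$ of (\ref{nonlinear}), continuous in $(h,\Phi,v_\nu)$.

The other two components of the flux satisfy a sharper estimate:
\begin{equation}\label{transflux}
|\Flux_\nu(X)\times v_\nu|\le Ck\eps^{3/2}.
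\end{equation}
Since $H_X=1$ away from the cores, we may compute the flux on the circle $s=h/2$ in the spherical piece. There $|N-v_\nu|+|Y|\le C\sqrt\eps$ and $|dN|\le Ck\sqrt\eps$, so $|d\phi_0|\le Ck\eps$. It follows that
\[
|dX|\le Ck\sqrt\eps,\qquad|dX\cdot v_\nu|\le Ck\eps,\qquad|N_X-v_\nu|+|X-c_U-v_\nu|\le C\sqrt\eps .
\]
Write the flux as $\oint dX\times\big((N_X-v_\nu)-(X-c_U-v_\nu)\big)$. Each term orthogonal to $v_\nu$ contains exactly one factor along $v_\nu$. We have $(N_X-v_\nu)\cdot v_\nu=O(\eps)$, and we integrate the term containing $X\cdot v_\nu$ by parts. This gives (\ref{transflux}).

\step{6}{closing the surface}
Let $D_e$ be the displacement from the center $c_U$ of the spherical piece at the start of $e$ to the center at its end. By (\ref{offset}),
\[
D_e=\sum_{\nu\subset e}\pm(1+d_\nu+\eps\beta_\nu)v_\nu ,
\]
with the signs for which $\pm v_\nu$ is close to $v_e$. Put $\mathcal P(\Psi)=\sum_e D_e\cdot\Psi_e$. The form $dX$ is exact if and only if $\mathcal P=0$ on $Z$.

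To compute $d_\nu$, note that $\phi^s_0=Y^s\cdot v_\nu+O(\eps)$ on the zone. Integrate $dY\cdot v_\nu$ from the two cores along a horizontal segment that avoids the nodes. Formula (\ref{Ezone}) holds along the whole segment, so $dY\cdot v_\nu/k\eps$ converges boundedly to $\re q\,|ds|$ in the outward direction. By the proof of (b), $Y/k\eps\to y$ on $\Gamma_\alpha$. On an annular piece, the values of $Y\cdot v_\nu$ at the core for its two zones cancel up to $o(k\eps)$. Comparing with (\ref{lambda}), we get
\begin{equation}\label{length}
\sum_{\nu\subset e}(d_\nu+\eps\beta_\nu)=k\eps\,(\lambda_e+o(1)).
\end{equation}

For each $h$, consider the following equations for $(v_\nu,\Phi)$:
\begin{equation}\label{reduced}
\big(\Flux_\nu/k\eps-\Phi_\nu\big)\times v_\nu=0,\qquad\mathcal P|_{T\Sigma}=0 .
\end{equation}
The two components of each $\Phi_\nu\times v_\nu$, together with $d\mathcal L(\Phi)|_{T\Sigma}$, are coordinates on the space of unknowns. This uses the regularity of the framework. By (\ref{transflux}) and the estimate $\mathcal P=d\mathcal L+O(k^{-m})$, the system (\ref{reduced}) is, in these coordinates, a fixed point problem for a continuous self-map of a product of balls. Browder's theorem \cite{Br} states that a family of such maps, continuous in a parameter ranging over a compact interval, has a connected set of fixed points that projects onto the interval. So (\ref{reduced}) has a connected set of solutions meeting both $h=h_-$ and $h=h_+$.

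Consider any of these solutions. By (\ref{nonlinear}) and (\ref{reduced}), $\Flux_\nu=k\eps\Phi_\nu$. The total flux out of each piece is thus zero, so $\int(a_U\cdot N)N_X\,\chi_U=0$. Since $N_X-N$ is negligible, this forces $a_U=0$. Hence $H_X=1$ everywhere, and $X$ is smooth by elliptic regularity.

The torque form $X\times(dX\times N_X)-|X|^2dX$ is now closed. Translating $X$ by a vector $c$ changes its period on $C_\nu$ by $c\times\Flux_\nu$. Cut $S$ along one circle $C_\nu$ in each cylinder. On each component, take the primitive $X$ for which the center of the piece containing $\Gamma_\alpha$ is the origin. Adding the torques gives $\sum_eD_e\times\Phi_e=0$. This says that $\mathcal P$ vanishes on $\mathfrak{so}(3)\Phi$. As $Z=T\Sigma\oplus\mathfrak{so}(3)\Phi\oplus\R\Phi$, only the number $\mathcal P(\Phi)$ remains.

By (\ref{transflux}) and (\ref{reduced}), $\pm v_\nu=v_e(\Phi)+O(\sqrt\eps)$, and so $\pm v_\nu\cdot v_e(\Phi)=1+O(\eps)$. It also follows that $d\mathcal L(\Phi)|_{T\Sigma}=O(\sqrt\eps)$. Hence $\Phi-\Phi^0=O(\sqrt\eps)$ and $\mathcal L(\Phi)=O(\eps)$. By (\ref{length}),
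\[
\mathcal P(\Phi)=\mathcal L(\Phi)+O(\eps)+k\eps\Big(\sum_e\tau_e\lambda_e+o(1)\Big)=k\eps\,\big(E+o(1)\big),
\]
where $E$ is evaluated on the flat surface with heights $h\ell_e$. For large $k$, this has opposite signs at $h_-$ and $h_+$. So it vanishes at some point of the connected set. There $X$ is an immersion of the closed surface $S$ with mean curvature one. Its conformal structure is as close to that of $S$ as we wish, if $[h_-,h_+]$ is short and $k$ is large.

\step{7}{the regular homotopy class}
Regular homotopy classes of immersions $S\to\R^3$ correspond bijectively to spin structures (cf.\ \cite{Pi}). The value of the induced spin structure on the core curve $C_e$ of the cylinder $e$ is given by the parity of $n_e$. By (\ref{parity}), we may take $(n_e-1)$ to be any cycle of the graph modulo $2$. The curves $C_e$ span a Lagrangian subspace of $H_1(S;\mathbb Z_2)$, and these $2^\gamma$ choices give all possible restrictions of a spin structure to it.

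Two spin structures with the same restriction differ by a sum of Poincar\'e duals of curves $C_e$. In Step 1, we may change the branch of $a$ by $2\pi i$ in one annular interpolation inside the cylinder $e$. This inserts one full rotation of $dX$ across that cylinder, which changes the spin structure by the dual of $C_e$. No estimate is affected. Hence every regular homotopy class occurs, and Lemma \ref{glue} is proved. \qed

\end{document}
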